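\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\QQ}{\bar{\mathbb Q}_\ell}
\newcommand{\AAA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathrm H}
\newcommand{\R}{\mathrm R}
\newcommand{\MM}{\mathcal M}
\newcommand{\SSS}{\mathcal S}
\newcommand{\KK}{\mathcal K}
\newcommand{\GGG}{\mathcal G}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Nm}{\mathrm{Nm}\,}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\pD}{{}^p\mathrm D}

\begin{document}
\title{Asymptotics of Divisor Sums for Polynomial Sequences over $\Fq[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an irreducible integer polynomial of degree at least $3$, Erd\H os found the order of magnitude of the sum of the divisor function over its values, and the asymptotic formula is an open problem. We solve this problem over $\Fq[t]$, for separable polynomials of every degree and every fixed $q$ that is large in terms of the degree. The formula has a power saving, and it extends to the higher divisor functions. We also prove the analogue of Martin's conjecture on smooth values, in a range that grows with $q$. Both results come from a vanishing theorem for $\ell$-adic cohomology, obtained from nearby cycles at infinity.
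\end{abstract}

\maketitle

\section{Introduction}

Let $\Fq$ be a finite field of characteristic $p$, and let $\MM_N$ be the set of monic polynomials of degree $N$ in $\Fq[t]$. For a non-zero $g\in\Fq[t]$, put $|g|=q^{\deg g}$, and let $d_k(g)$ be the number of $k$-tuples of monic polynomials whose product is $g$ up to a constant. Let $F\in\Fq[t,x]$ be irreducible, and separable of degree $e\geq2$ in $x$. We write $F(f)=F(t,f(t))$ and consider the sum
$$\sum_{f\in\MM_N}d_k(F(f))$$
for $q$ fixed and $N\to\infty$.

Over the integers, Erd\H os \cite{Er} proved that $\sum_{n\leq X}d_2(F(n))$ has order $X\log X$ for irreducible $F$. An asymptotic formula is known for quadratic $F$, see \cite{Ho}, and is open in degree at least $3$. The same obstacle appears over $\Fq[t]$. Congruences count the divisors of $F(f)$ of degree at most $N$, while already for $k=2$ one needs the divisors of degree up to $eN/2$.

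We show that this obstacle can be overcome once $q$ exceeds a constant depending only on $e$ and $k$. Let $\omega(m)$ be the number of roots of $F$ modulo $m$, and put
$$\mathfrak S_k(F)=\prod_{\varpi}\Bigl(1-\frac1{|\varpi|}\Bigr)^{k-1}\sum_{v\geq0}\frac{d_{k-1}(\varpi^v)\,\omega(\varpi^v)}{|\varpi|^v},$$
where the primes $\varpi$ of $\Fq[t]$ are ordered by degree.

\begin{thm}\label{divisor}
Let $k\geq2$ and $q\geq(e+2k+3)^{1280e^2}$. There is a polynomial $P$ of degree $k-1$, with leading coefficient $e^{k-1}\mathfrak S_k(F)/(k-1)!>0$, such that
$$\sum_{f\in\MM_N}d_k(F(f))=q^NP(N)+O_{F,k,q}\bigl(q^{N-\frac{N}{400e}}\bigr).$$
\end{thm}

The condition on $q$ involves neither the characteristic nor the degree of $F$ in $t$. In particular, large prime fields and large fields of characteristic $2$ are allowed. For example, if $k=2$ and $F=x^3+t$ with $p\neq3$, we get
$$\sum_{f\in\MM_N}d_2(f^3+t)=\bigl(3\mathfrak S_2(F)N+c_q\bigr)q^N+O\bigl(q^{N-N/1200}\bigr)$$
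with a constant $c_q$. We have not tried to optimize the numerical constants.

The method also controls the large prime factors of $F(f)$. Let $\rho$ be Dickman's function. Martin \cite{Ma} predicted the integer version of the next statement, and derived it in a restricted range from a uniform form of Schinzel's hypothesis.

\begin{thm}\label{smooth}
Let $F_1,\ldots,F_r\in\Fq[t,x]$ be pairwise non-associate irreducible polynomials, separable of positive degree in $x$, whose degrees in $x$ add up to $e\geq2$. Let $1\leq u_1,\ldots,u_r\leq u$ and $q\geq(e+2u+5)^{1280e^2}$. As $N\to\infty$, the proportion of $f\in\MM_N$ such that, for every $j$, all prime factors of $F_j(f)$ have degree at most $\deg F_j(f)/u_j$ tends to $\rho(u_1)\cdots\rho(u_r)$.
\end{thm}

We now outline the proof. To a partition $\lambda$ of $n$ one attaches a function $s_\lambda$ on the monic polynomials of degree $n$. On a square-free polynomial, it is the character of $S_n$ indexed by $\lambda$, evaluated at Frobenius. Cauchy's identity gives
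$$d_k(g)=\sum_\lambda s_\lambda(1^k)\,s_\lambda(g),$$
where $s_\lambda(1^k)$ is the dimension of the corresponding representation of $GL_k$. If $n-\lambda_1$ is small, then $s_\lambda(g)$ is a sum over small divisors of $g$, and its mean on the values of $F$ is computed by congruences. These terms give $P(N)$.

If $n-\lambda_1$ is large, then the representation contains a vector that is antisymmetric in many disjoint pairs of roots of $F(f)$. We take $N$ of the roots as coordinates, including these pairs. Artin's vanishing theorem reduces the top cohomology to the locus where almost all the coordinates are in prescribed positions. We choose the positions so that $f$ is forced to the hyperplane at infinity, with many triple zeros there. Each triple zero kills one degree of the nearby cycles, and these gains add up by the K\"unneth formula. Thus a number of cohomology groups proportional to $N$ vanish. An exponential bound for the Betti numbers and Deligne's theorem then give a power saving.

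The underlying result is Theorem \ref{mean}, which says that the mean of $s_\lambda$ decays exponentially in $n-\lambda_1$, uniformly in $N$. The size condition on $q$ comes from the Betti numbers. We do not know how to remove it, or how to treat all $u$ over a single field in Theorem \ref{smooth}.

{\bf Remarks}. For fixed $N$ and $q\to\infty$, the factorization statistics of $F(f)$ were found by Entin \cite{En}. For fixed large $q$, Sawin \cite{Sa1,Sa2} treated factorization functions in short intervals and square-free progressions. Sawin and Shusterman \cite{SS} proved M\"obius cancellation on separable polynomial sequences and the quadratic Bateman-Horn conjecture, for $q$ large in terms of $p$ and $e$. Gou, Wang and Xu \cite{GWX} recently counted prime pairs over all large fields of odd order. See \cite{Le} for the order of magnitude of divisor moments, and \cite{OA} for the integer version of Theorem \ref{smooth} for the pair $x$, $x+1$. As far as we know, neither theorem was known for fixed $q$ for an absolutely irreducible polynomial of degree at least $3$.

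Several tools come from earlier work. The functions $s_\lambda$ and their sheaves are those of \cite{Sa1}, which builds on \cite{HM}. Separating the partitions according to $n-\lambda_1$ is the point of view of representation stability \cite{CEF}. Combining Artin's theorem with a local vanishing statement on the boundary goes back to \cite{CDO}, and is also used in \cite{SS}.

\section{Cohomology of the family $f\mapsto F(t,f(t))$}\label{geometry}

In this section we work over $K=\bar{\mathbb F}_q$, with coefficients in $\QQ$ for a prime $\ell\neq p$, and we omit Tate twists. We use three facts about the perverse $t$-structure \cite[2.2.5, 4.1.10, 4.1.2]{BBD}.
\begin{enumerate}
\item[(P1)] Direct image by a quasi-finite map preserves $\pD^{\geq a}$.
\item[(P2)] Restriction to a Cartier divisor sends $\pD^{\geq a}$ to $\pD^{\geq a-1}$.
\item[(P3)] On an affine scheme, an object of $\pD^{\geq a}$ has $\HH^j_c=0$ for $j<a$.
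\end{enumerate}

Let $a:\AAA^n\to\AAA^n/S_n$ be the map from ordered roots to monic polynomials. A representation $V$ of $S_n$ defines the sheaf $(a_\star\QQ\otimes V)^{S_n}$, whose stalks have dimension at most $\dim V$. For the irreducible representation $V_\lambda$ we call this sheaf $\SSS_\lambda$. The \emph{sign sheaf} $\SSS_{(1^n)}$ is a local system of rank one on the square-free polynomials, extended by zero. Induction from a Young subgroup corresponds to direct image from the space of factorizations with given degrees.

Let $G_1,\ldots,G_s\in K[t,x]$ be irreducible, of degrees $e_i\geq1$ in $x$. Suppose that $G=\prod G_i$ is separable of degree $e\geq2$ in $x$. Let $\Delta\in K[t]$ be monic and square-free, and vanish at the zeros of the leading coefficient and of the discriminant of $G$. Put $B=\AAA^1\setminus\{\Delta=0\}$. The part of the curve $G=0$ above $B$ is a finite \'etale cover $C=\coprod C_i$ of $B$, of degree $e$. Let $\pi:\bar C\to\PP^1$ be its smooth completion.

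Throughout, $N$ is large in terms of $G$ and $\Delta$. For $f$ monic of degree $N$, the polynomial $G_i(f)$ then has degree $e_iN+a_i$, where $a_i\geq0$ and the leading coefficient do not depend on $f$. Write
$$G_i(f)=\mathrm{const}\cdot b_i(f)\,g_i(f),$$
with both factors monic, $b_i(f)$ dividing a power of $\Delta$, and $g_i(f)$ prime to $\Delta$. The divisor $D_f$ of $x-f(t)$ on $C$ has at most one point in each fibre. Its part on $C_i$ maps isomorphically onto the divisor of $g_i(f)$.

Fix monic $b_1,\ldots,b_s$ dividing a power of $\Delta$, and suppose that $b=\prod b_i$ has degree at most $N/8$. Let $U\subseteq\AAA^N$ be the locally closed set of $f$ with $b_i(f)=b_i$ for all $i$. This condition depends only on $f$ modulo $b\Delta$. On $U$ we have
$$n_i:=\deg g_i(f)\geq7N/8,\qquad \sum n_i\geq N.$$
For partitions $\lambda^i$ of $n_i$, we write $\SSS_\lambda=\bigotimes_ig_i^\star\SSS_{\lambda^i}$, a sheaf on $U$.

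\begin{lem}\label{betti}
Let $J\geq1$, and suppose that $\lambda^i_{J+1}\leq J$ for all $i$. Then $\dim V_{\lambda^i}\leq(2J)^{n_i}$, and
$$\sum_j\dim\HH^j_c(U,\SSS_\lambda)\ll_{G,\Delta,J}(e+2J+3)^{8eN}.$$
\end{lem}

\begin{proof}
Cut $\lambda^i$ into its first $J$ rows and the at most $J$ columns below them. By the Littlewood-Richardson rule, $V_{\lambda^i}$ is a summand of a representation induced from $J$ trivial characters and $J$ sign characters. This gives the first bound. It also reduces the second one to the variety of factorizations
$$g_i(f)=m_{i,1}\cdots m_{i,2J}$$
with given degrees, with the sign sheaf on the last $J$ factors.

The sign sheaf is given by a Ramanujan sum. Let $m$ be monic of degree $l\geq1$. For a unit $y$ modulo $m$, let $\theta(y)$ be the coefficient of $t^{l-1}$ in its representative of degree less than $l$. Let $\mathcal L_\psi$ be a non-trivial Artin-Schreier sheaf, and take the compactly supported cohomology of $\mathcal L_{\psi(\theta(y))}$ along $y$. If $m$ is square-free, then $\theta(y)=\sum_{m(z)=0}y(z)/m'(z)$. The result is then the $l$-th tensor power of a line placed in degree $1$, on which $S_l$ acts by the sign. If $z$ is a multiple root of $m$, then translation by multiples of $m/(t-z)$ preserves the units and translates $\theta$, so the result is zero. We therefore obtain the sign sheaf, up to a shift.

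It remains to bound the Betti numbers of an Artin-Schreier sheaf with linear phase on the following affine variety. The variables are $f$, the $m_{i,j}$, and three polynomials $y,y',y''$ of degree less than $\deg m$ for each non-constant factor $m$ carrying a sign. The equations are
$$G_i(f)=\mathrm{const}\cdot b_i\prod_jm_{i,j},\qquad yy'-1=my''.$$
We add $O(1)$ variables and equations to invert $\prod_jm_{i,j}$ at the zeros of $\Delta$. Variables and equations together number at most $8eN+O(1)$, and all degrees are at most $e+2J+1$. Katz \cite[Theorem 12]{Ka} bounds the sum of the compact Betti numbers by $3(D+2)^{n+r}$ for $n$ variables and $r$ equations, when the equations and the phase have degree at most $D$. The lemma follows.
\end{proof}

We turn to the vanishing of cohomology. Put
$$\delta=\lfloor N/(40e)\rfloor,\qquad w=4\delta+1.$$
Choose a finite set of indices $\alpha$, each with a component $C_{i(\alpha)}$ and a degree $m_\alpha\in\{1,2\}$. We require that the degrees on $C_i$ add up to $n_i$, and that exactly $w$ indices have degree $2$. We call these \emph{pairs}, and the other indices \emph{singles}.

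Let $Y$ be the variety of tuples $(f,(M_\alpha))$, where $f\in U$, each $M_\alpha$ is a reduced effective divisor of degree $m_\alpha$ on $C_{i(\alpha)}$, and $\sum M_\alpha\leq D_f$. Equality holds for degree reasons. Let $L$ be the tensor product on $Y$ of the sign sheaves of the pairs.

To compactify $Y$, write $f=t^N+v/\tau$, where $v$ lies in the space $V=\HH^0(\PP^1,\mathcal O(N-1))$ of polynomials of degree less than $N$. Put $\xi=x-t^N$, and let $E$ be the sum of $\pi^\star(\infty)$ and the polar divisor of $x$. Then $\tau\xi-\pi^\star v$ is a section of $\pi^\star\mathcal O(N-1)\otimes\mathcal O(E)$. For $(v,\tau)\neq0$ it is non-zero on every component of $\bar C$. Let $D(v,\tau)$ be its divisor. It restricts to $D_f$ on $C$ when $\tau\neq0$, and
\begin{equation}\label{infinity}
D(v,0)=\pi^\star\dv(v)+E.
\end{equation}
The projective scheme
$$\bar Y=\Bigl\{((v:\tau),(M_\alpha))\in\PP^N\times\prod_\alpha\Sym^{m_\alpha}\bar C_{i(\alpha)}\ :\ \sum M_\alpha\leq D(v,\tau)\Bigr\}$$
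is finite over $\PP^N$, and contains $Y$ as a locally closed subset. Extend $L$ by zero to $\bar Y$, and let $\KK$ be its Verdier dual. Then
\begin{equation}\label{duality}
\HH^j_c(Y,L)^\vee=\HH^{-j}(\bar Y,\KK).
\end{equation}

We study the stalks of $\KK$ on $\tau=0$ through nearby cycles. Let $Z$ be a $K$-scheme of finite type with a function $\tau$, let $\GGG$ be a constructible sheaf on $Z$, and let $z$ be a closed point with $\tau(z)=0$. Denote by $\Theta(\GGG,z)$ the stalk at $z$ of the nearby cycles of the Verdier dual of $\GGG$, where the dual is taken on the generic fibre of $\tau$. It has the following properties.
\begin{enumerate}
\item[(N1)] If $\phi$ is smooth of relative dimension $r$, then $\Theta(\phi^\star\GGG,z)=\Theta(\GGG,\phi(z))[2r]$.
\item[(N2)] On $Z_1\times_{\AAA^1}Z_2$ we have $\Theta(\GGG_1\boxtimes\GGG_2,(z_1,z_2))=\Theta(\GGG_1,z_1)\otimes\Theta(\GGG_2,z_2)$.
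\item[(N3)] If $\phi$ is finite, then $\Theta(\phi_\star\GGG,z)=\bigoplus_{\phi(z')=z}\Theta(\GGG,z')$.
\item[(N4)] If the generic fibre has dimension at most $r$, then $\Theta(\GGG,z)$ lies in degrees $\geq-2r$.
\end{enumerate}
Here (N2) is Gabber's K\"unneth formula \cite[Th\'eor\`eme 4.7]{Il}, and the rest is standard.

Let $\hat Y$ be the pull-back of $\bar Y$ to $(V\times\AAA^1)\setminus\{0\}$. Its fibres over $\tau\neq0$ are copies of the part $\tau\neq0$ of $\bar Y$. Fix a closed point $z=(v_0,0,(M^0_\alpha))$ of $\hat Y$. The complex $\KK$ is the direct image of its restriction to $\tau\neq0$. Hence, with $I$ the inertia group at $\tau=0$, its stalk at the image of $z$ is
\begin{equation}\label{inertia}
\KK_z=\R\Gamma(I,\Theta(L,z)).
\end{equation}

Let $\Sigma\subset\PP^1$ consist of the points outside $B$ and the multiple zeros of $v_0$. Let $\nu(z)$ be the degree of the part of $\dv(v_0)$ supported on $\Sigma$. Call $y\in B$ \emph{good} if $v_0$ has a zero of order exactly $3$ at $y$, and $M^0_\alpha=2P$ for some pair $\alpha$ and some $P$ above $y$. Let $y_1,\ldots,y_h$ be the good points. Put $\Sigma_c=\{y_c\}$ for $1\leq c\leq h$, and let $\Sigma_0$ be the rest of $\Sigma$.

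Let $M^0_{\alpha,c}$ be the part of $M^0_\alpha$ above $\Sigma_c$. Define $\hat Y_c$ as the scheme of tuples $(v,\tau,(M_{\alpha,c})_\alpha)$ with $(v,\tau)\neq0$, where $M_{\alpha,c}$ is a divisor on $\bar C_{i(\alpha)}$ of the same degree as $M^0_{\alpha,c}$, and $\sum_\alpha M_{\alpha,c}\leq D(v,\tau)$. It is finite over $(V\times\AAA^1)\setminus\{0\}$, and $z$ determines a point $z_c$ on it.

Let $L_c$ be the product of the sign sheaves on the locus where $\tau\neq0$ and the $M_{\alpha,c}$ are reduced and supported on $C$, extended by zero to $\hat Y_c$. For $c=0$ we also impose the condition $f\in U$ before extending by zero. By (N4), the complex $\Theta(L_c,z_c)$ lies in degrees $\geq-2N$.

\begin{lem}\label{triple}
For $c\geq1$, the complex $\Theta(L_c,z_c)$ lies in degrees $\geq-2N+1$.
\end{lem}

\begin{proof}
Let $T$ be the strict henselization of $V\times\AAA^1$ at $(v_0,0)$. Its geometric generic fibre $T_{\bar\eta}$ over the $\tau$-line is normal and connected, because $\tau$ is smooth. Put $u=t-y_c$. Let $P_1=P,P_2,\ldots,P_e$ be the points above $y_c$, and let $\xi_a\in K[[u]]$ be the expansion of $\xi$ at $P_a$. The constant terms $\xi_a(0)$ are distinct.

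The part $Z_a$ of $D(v,\tau)$ near $P_a$ is given by $v=\tau\xi_a$, and is finite and flat of degree $3$ over $T$. Let $T^\circ\subseteq T_{\bar\eta}$ be the open set where all the $Z_a$ are \'etale. We claim that $T^\circ$ is non-empty, and that its monodromy group $\Gamma\subseteq S_3^e$ contains $S_3\times1\times\cdots\times1$.

Write $v_0=u^3v_1$, and map $\mathrm{Spec}\,K[[\epsilon,\tau,\gamma]]$ to $T$ by
$$v=u^2(u-\epsilon)v_1+\tau\bigl(\xi_1(0)+\xi_1'(0)u\bigr)+\gamma.$$
Let $\Omega$ be an algebraic closure of the fraction field of $K[[\epsilon,\tau]]$. We obtain a map $\mathrm{Spec}\,\Omega[[\gamma]]\to T_{\bar\eta}$.

For $a\neq1$ and $\gamma=0$, the equation of $Z_a$ reads $\tau=u^2(u-\epsilon)\cdot(\text{a unit of }K[[u]])$. The lowest homogeneous part of the $u$-derivative of the right side is a non-zero multiple of $3u^2-2\epsilon u$. This is non-zero in every characteristic. Therefore $Z_a$ is \'etale over $\Omega$, and splits over $\Omega[[\gamma]]$.

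The equation of $Z_1$ reads
$$-\gamma=u^2\bigl((u-\epsilon)v_1+\tau\eta(u)\bigr),\qquad\eta\in K[[u]].$$
The same derivative computation, modulo $\tau$, shows that $Z_1$ is \'etale over $\Omega((\gamma))$. At $\gamma=0$ its Weierstrass cubic has the double root $u=0$ and a different simple root in $\Omega$. The constant term of the cubic is $\gamma$ times a unit. So over $\Omega[[\gamma]]$ the cubic is the product of a linear factor and a separable Eisenstein quadratic. Thus $T^\circ$ is non-empty, and $\Gamma$ contains an element $(\sigma,1,\ldots,1)$ with $\sigma$ a transposition.

The equation $v=\tau\xi_1$ can be solved for the constant coefficient of $v$. Hence $Z_1$ is the strict henselization of a smooth scheme over the $\tau$-line, and its geometric generic fibre is irreducible. So $\Gamma$ is transitive on the three points of $Z_1$. The $\Gamma$-conjugates of $(\sigma,1,\ldots,1)$ now generate $S_3\times1\times\cdots\times1$, which proves the claim.

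Let $\GGG$ be the direct image of $L_c$ from the strict henselization of $\hat Y_c$ at $z_c$ to $T$. On $T^\circ$ it corresponds to an external product of representations of $S_3$. The first factor is $\mathrm{Ind}_{S_2}^{S_3}\mathrm{sgn}$, because $M^0_\alpha=2P_1$ for some pair. This factor has no invariants. By (N3), $\Theta(L_c,z_c)$ is the cohomology of $T_{\bar\eta}$ with coefficients in the dual of $\GGG$. The complement of $T^\circ$ has smaller dimension, so it contributes only in degrees $>-2N$. We conclude that
$$\HH^{-2N}(\Theta(L_c,z_c))=\HH^0(T^\circ,\GGG^\vee)=0.$$
\end{proof}

\begin{prop}\label{stalk}
Suppose that $z$ has $h$ good points, and that $e\,\nu(z)+\deg E+\deg(b\Delta)\leq N$. Then $\KK_z$ lies in degrees $\geq-2N+h$.
\end{prop}

\begin{proof}
Let $Y'$ be the fibre product of $\hat Y_0,\ldots,\hat Y_h$ over $V\times\AAA^1$, with the sheaf $\bigotimes L_c$. The strict henselizations of $\hat Y$ at $z$ and of $Y'$ at $(z_c)_c$ are isomorphic, compatibly with the sheaves. Indeed, a divisor near $M^0_\alpha$ splits uniquely into parts near the different points of $M^0_\alpha$, and the sign sheaf splits accordingly. By (\ref{infinity}), the points that do not lie above $\Sigma$ are simple points of $D(v_0,0)$ in $C$. They deform uniquely with $(v,\tau)$, and contribute constant factors to the sheaf.

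We next show that each $L_c$ depends on only a few coordinates of $v$, and that these sets of coordinates are independent. Consider the divisors on $\PP^1$
$$Q_c=\pi_\star\sum_\alpha M_{\alpha,c}\quad(c\geq1),\qquad Q_0=\pi_\star\sum_\alpha M_{\alpha,0}+\dv(b\Delta),$$
where $\dv(b\Delta)$ is the divisor of zeros on $\AAA^1$. Let $r_c=\deg Q_c$. The $Q_c$ are disjoint near $z$. By (\ref{infinity}) and the hypothesis, $\sum r_c\leq N$.

Since $\sum_\alpha M_{\alpha,c}\leq\pi^\star Q_c$, the equations of $\hat Y_c$ involve $v$ only through its restriction $\varphi$ to $Q_c$. Let $W_c$ be the scheme of tuples $(\tau,(M_{\alpha,c})_\alpha,\varphi)$, where $\varphi$ is a section of $\mathcal O(N-1)$ on $Q_c$ such that $\tau\xi-\pi^\star\varphi$ vanishes on $\sum_\alpha M_{\alpha,c}$. The sheaf $L_c$ is pulled back from $W_c$. For $c=0$ this uses that the condition $f\in U$ depends only on $f$ modulo $b\Delta$.

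The space $V$ has dimension $N$, and surjects onto the sections of $\mathcal O(N-1)$ on any divisor of degree at most $N$. By the Chinese remainder theorem, the maps
$$\hat Y_c\to W_c,\qquad Y'\to W_0\times_{\AAA^1}\cdots\times_{\AAA^1}W_h$$
are therefore smooth near the given points, of relative dimensions $N-r_c$ and $N-\sum r_c$. Applying (N1) and (N2), we get
$$\Theta(L,z)[-2N]\cong\bigotimes_{c=0}^h\Theta(L_c,z_c)[-2N].$$
The factor with $c=0$ lies in degrees $\geq0$. The other factors lie in degrees $\geq1$ by Lemma \ref{triple}. The result follows from (\ref{inertia}).
\end{proof}

\begin{prop}\label{vanishingY}
We have $\HH^j_c(Y,L)=0$ for $j\geq2N-\delta$.
\end{prop}

\begin{proof}
We select all $w$ pairs and $N-2w$ singles, and give each selected index a \emph{base position} supported on $C$, as follows.
\begin{enumerate}
\item Each pair $\alpha$ gets a position $2P_\alpha$. One single on the same component is attached to it, and gets the position $P_\alpha$. Put $y_\alpha=\pi(P_\alpha)$.
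\item We form $\delta+1$ \emph{couples} of singles. The two members of a couple get distinct points in one fibre of $\pi$.
\item The other $N-3w-2(\delta+1)$ selected singles get one point each.
\end{enumerate}
Apart from the coincidences just prescribed, all base positions lie in different fibres. These choices are possible because $e\geq2$, $n_i\geq3w+2(\delta+1)$ and $\sum n_i\geq N$.

Let $S$ be the product of the $\Sym^{m_\alpha}\bar C_{i(\alpha)}$ over the selected indices. It has dimension $N$. Let $\sigma:\bar Y\to S$ be the projection. Its restriction to $Y$ is quasi-finite, since a divisor of degree $N$ contained in $D_f$ determines the monic polynomial $f$. Also $\KK$ is the direct image of the dual of $L$ on $Y$, and this dual lies in $\pD^{\geq-N}$. So (P1) gives
$$\R\sigma_\star\KK\in\pD^{\geq-N}(S).$$

Stratify the factors of $S$ according to their base positions:
$$\bar C_i=(\bar C_i\setminus P)\sqcup\{P\},\qquad \Sym^2\bar C_i=\Sym^2(\bar C_i\setminus P)\sqcup\bigl(P+(\bar C_i\setminus P)\bigr)\sqcup\{2P\}.$$
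Give $S$ the product stratification. By (\ref{duality}), it suffices to show for each stratum $S'$ that
\begin{equation}\label{stratum}
\HH^j_c(S',\R\sigma_\star\KK)=\HH^j_c(\sigma^{-1}(S'),\KK)=0\qquad\text{for }j\leq-2N+\delta.
\end{equation}
Let $m=\dim S'$. The stratum is affine, and its closure is obtained from $S$ by passing $N-m$ times to a Cartier divisor. By (P2) and (P3), the groups in (\ref{stratum}) vanish for $j<-2N+m$. This settles the case $m>\delta$.

Suppose that $m\leq\delta$, and let $z$ be a closed point above $S'$. Exactly $m$ of the $N$ selected points are away from their base positions. So some couple is in its base position. Since $D_f$ has at most one point in each fibre above $B$, we must have $\tau=0$ at $z$. Let $v_0$ be the $v$-coordinate of $z$.

Let $R$ be the divisor on $B$ formed by the $3y_\alpha$ and, with multiplicity one, the images of the other base positions. It has degree $N-\delta-1$, while $\dv(v_0)$ has degree $N-1$. By (\ref{infinity}),
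$$\dv(v_0)=R'+R'',\qquad 0\leq R'\leq R,\quad \deg R'\geq\deg R-m,\quad R''\geq0.$$
Here $R'$ is the part of $R$ forced by the points in base position. In particular $\deg R''\leq2\delta$.

The divisor $R$ is supported on $B$, and is reduced away from the $y_\alpha$. Hence
$$\nu(z)\leq3w+2\deg R''\leq16\delta+3.$$
As $16e\delta\leq2N/5$ and $\deg b\leq N/8$, the hypothesis of Proposition \ref{stalk} holds for large $N$.

The point $y_\alpha$ is good if the pair $\alpha$ and its attached single are in base position and $y_\alpha$ is outside the support of $R''$. This happens for at least $w-\delta-2\delta=\delta+1$ pairs. So all stalks of $\KK$ on $\sigma^{-1}(S')$ lie in degrees $\geq-2N+\delta+1$, and (\ref{stratum}) follows.
\end{proof}

\begin{cor}\label{vanishing}
If $\deg b\leq N/8$ and $\sum_i(n_i-\lambda^i_1)\geq N/8$, then $\HH^j_c(U,\SSS_\lambda)=0$ for $j\geq2N-\lfloor N/(40e)\rfloor$.
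\end{cor}

\begin{proof}
A column of height $l$ contains at least $(l-1)/2$ disjoint pairs of boxes. The columns of the $\lambda^i$ therefore contain at least $N/16\geq w$ disjoint pairs. Each $V_{\lambda^i}$ contains the sign character of its column group. Hence $\boxtimes_iV_{\lambda^i}$ is a summand of the representation induced from the sign character of a group generated by $w$ disjoint transpositions. For the corresponding choice of pairs, $\SSS_\lambda$ is then a summand of the direct image of $L$ on $U$. Now apply Proposition \ref{vanishingY}.
\end{proof}

\section{The mean values of Schur functions}

We use the notation of \cite{Mac} for symmetric functions. Let $\kappa$ be a finite field, and consider the functions on the monic polynomials of $\kappa[t]$ under Dirichlet convolution. There is a ring homomorphism from symmetric functions to this ring which sends $h_n$ to the indicator of degree $n$. It sends the power sum $p_n$ to the von Mangoldt function restricted to degree $n$. We write $\Phi(g)$ for the value at $g$ of the image of $\Phi$.

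The value $s_\lambda(g)$ is the trace of Frobenius on the stalk of $\SSS_\lambda$ at $g$. Indeed, the corresponding statement is clear for the permutation representations and the products of the $h_n$, and these span.

Expanding the Jacobi-Trudi determinant along its first row gives
\begin{equation}\label{firstrow}
s_{(n-|\mu|,\mu)}=\sum_{i\geq0}(-1)^ih_{n-|\mu|+i}\,s_{\mu/(1^i)}.
\end{equation}
Put $\chi_\mu=\sum_i(-1)^is_{\mu/(1^i)}$. This function is supported in degrees at most $|\mu|$, and for $\deg g=n$ we get
\begin{equation}\label{typeI}
s_{(n-|\mu|,\mu)}(g)=\sum_{m\mid g}\chi_\mu(m).
\end{equation}

Let $F_1,\ldots,F_r$ be as in Theorem \ref{smooth}, and put $F=\prod F_j$. Let $G_j$ be an absolutely irreducible factor of $F_j$, defined over the field $\kappa_j$ of degree $c_j$ over $\Fq$, such that $F_j$ is a constant times the norm $\Nm G_j$. We apply Section \ref{geometry} to the family of all conjugates of the $G_j$, with $\Delta\in\Fq[t]$. From now on, implied constants may depend on $F$, $q$ and $J$.

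For $f\in\MM_N$, write $G_j(f)=\mathrm{const}\cdot b_j(f)g_j(f)$ in $\kappa_j[t]$ as before. A prime not dividing $\Delta$ divides at most one conjugate of $G_j(f)$. Hence the norm is a bijection from the prime factors of $g_j(f)$ to the prime factors of $F_j(f)$ that do not divide $\Delta$. It preserves multiplicities, and multiplies degrees by $c_j$.

Let $\mathbf b=(b_j)$ be a tuple of monic $b_j\in\kappa_j[t]$ dividing a power of $\Delta$, and let $\mu=(\mu^j)$ be a tuple of partitions. Put
$$H=H(\mathbf b,\mu)=\sum_jc_j(\deg b_j+|\mu^j|).$$
With $n_j=\deg G_j(f)-\deg b_j$ and $\lambda^j=(n_j-|\mu^j|,\mu^j)$, define
$$T_N(\mathbf b,\mu)=q^{-N}\sum_{f\in\MM_N,\ \mathbf b(f)=\mathbf b}\ \prod_js_{\lambda^j}(g_j(f)).$$
If some $\lambda^j$ is not a partition, we put $T_N(\mathbf b,\mu)=0$. Thus $T_N=0$ unless $H\leq eN+O(1)$.

\begin{lem}\label{stable}
There are an integer $N_1$ and numbers $A(\mathbf b,\mu)$ such that $T_N(\mathbf b,\mu)=A(\mathbf b,\mu)$ whenever $N\geq2H+N_1$. Namely, $A(\mathbf b,\mu)$ is the mean value of the periodic function
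$$f\longmapsto\mathbf 1_{\mathbf b(f)=\mathbf b}\prod_j\ \sum_{m_j\mid G_j(f),\ (m_j,\Delta)=1}\chi_{\mu^j}(m_j).$$
\end{lem}

\begin{proof}
In this range $n_j\geq2|\mu^j|$, so the $\lambda^j$ are partitions, and we may use (\ref{typeI}). For fixed $(m_j)$, the conditions on $f$ are periodic modulo $\Delta\prod_j\Nm(b_jm_j)$. This polynomial has degree at most $H+\deg\Delta\leq N$, so $\MM_N$ is equidistributed modulo it.
\end{proof}

Call $\mu$ \emph{$J$-admissible} if $\mu^j_J\leq J$ for all $j$. Equivalently, $\lambda^j_{J+1}\leq J$ for all $j$. The number of $(\mathbf b,\mu)$ with $\mu$ admissible and a given value of $H$ is bounded by a polynomial in $H$.

\begin{thm}\label{mean}
Let $q\geq(e+2J+3)^{1280e^2}$. For large $N$, uniformly in $\mathbf b$ and in the $J$-admissible $\mu$, we have
\begin{enumerate}
\item $T_N(\mathbf b,\mu)\ll q^{-N/(160e)}$ if $H\geq N/4$;
\item $A(\mathbf b,\mu)\ll q^{-H/(80e)}$;
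\item $T_N(\mathbf b,\mu)\ll q^{-H/(160e^2)}$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), put $b=\prod\Nm b_j$, and suppose first that $\deg b\leq N/8$. Then $\sum c_j|\mu^j|\geq N/8$. Give each conjugate of $G_j$ the partition $\lambda^j$ and the corresponding conjugate of $b_j$. The resulting $U$ and $\SSS_\lambda$ are defined over $\Fq$, and $\SSS_\lambda$ is punctually pure of weight $0$.

Frobenius permutes the $c_j$ tensor factors belonging to $F_j$ cyclically. Its trace on their product is therefore the trace of its $c_j$-th power on one factor, which is $s_{\lambda^j}(g_j(f))$. By the trace formula, $q^NT_N$ is the alternating trace of Frobenius on $\HH^\star_c(U,\SSS_\lambda)$. By \cite[3.3.1]{De}, the eigenvalues on $\HH^i_c$ have absolute value at most $q^{i/2}$. Lemma \ref{betti} and Corollary \ref{vanishing} now give
$$T_N\ll(e+2J+3)^{8eN}q^{-N/(80e)}\leq q^{-N/(160e)}.$$

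Suppose next that $\deg b>N/8$. The roots of $F$ in an algebraic closure of the completion at a prime $\varpi\mid\Delta$ are distinct. So $\varpi^v\mid F(f)$ forces $f$ to be within $O(|\varpi|^{-v})$ of one of them. The condition $b\mid F(f)$ therefore confines $f$ to $O(1)$ classes modulo a polynomial of degree $\deg b-O(1)$. It holds for a proportion $O(q^{-N/8})$ of $\MM_N$. By Lemma \ref{betti}, each term of the sum is $O((2J)^{eN})=O(q^{N/(160e)})$. This proves (1).

For (2), we may discard the finitely many $(\mathbf b,\mu)$ with bounded $H$. For the others, apply (1) with $N=2H+N_1$ and use Lemma \ref{stable}.

Finally, (3) follows from (1) if $H\geq N/4$, because we may assume $H\leq eN+O(1)$. If $H<N/4$, it follows from (2) and Lemma \ref{stable}.
\end{proof}

\section{The divisor sums}

We now prove Theorem \ref{divisor}. Take $r=1$ and $J=k$, and drop the index $j$. Put $n=\deg G(f)=(eN+a)/c$, where $a$ is a constant.

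By Cauchy's identity, $(\sum_ih_i)^k=\sum_\lambda s_\lambda(1^k)s_\lambda$. Only partitions with at most $k$ rows occur. For $\mu$ with at most $k-1$ rows, Weyl's dimension formula gives $s_{(n-|\mu|,\mu)}(1^k)=D_\mu(n)$, where
$$D_\mu(n)=s_\mu(1^{k-1})\prod_{i=1}^{k-1}\frac{n-|\mu|-\mu_i+i}{i}.$$
Since $d_k(F(f))=d_k(\Nm b(f))\,d_k(g(f))$, we obtain
\begin{equation}\label{expansion}
q^{-N}\sum_{f\in\MM_N}d_k(F(f))=\sum_{b,\mu}d_k(\Nm b)\,D_\mu(n-\deg b)\,T_N(b,\mu).
\end{equation}
Define
$$P(N)=\sum_{b,\mu}d_k(\Nm b)\,D_\mu(n-\deg b)\,A(b,\mu).$$
The factors $d_k(\Nm b)$ and the coefficients of $D_\mu(n-\deg b)$ are bounded by polynomials in $H$. By Theorem \ref{mean}(2), the series converges and defines a polynomial of degree at most $k-1$.

\begin{cor}\label{error}
The left side of (\ref{expansion}) is $P(N)+O(q^{-N/(400e)})$.
\end{cor}

\begin{proof}
For large $N$, the terms with $H<N/4$ in the two sums agree by Lemma \ref{stable}. The other terms of (\ref{expansion}) contribute $N^{O(1)}q^{-N/(160e)}$, by Theorem \ref{mean}(1). The other terms of $P(N)$ contribute $N^{O(1)}q^{-N/(320e)}$, by Theorem \ref{mean}(2).
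\end{proof}

It remains to identify the leading coefficient.

\begin{prop}
The product $\mathfrak S_k(F)$ converges to a positive number, and the coefficient of $N^{k-1}$ in $P$ is $e^{k-1}\mathfrak S_k(F)/(k-1)!$.
\end{prop}

\begin{proof}
The coefficient is $(e/c)^{k-1}\mathcal A(1)/(k-1)!$, where
$$\mathcal A(z)=\sum_{b,\mu}d_k(\Nm b)\,A(b,\mu)\,s_\mu(1^{k-1})z^{|\mu|}.$$
This series converges absolutely for $|z|\leq1$. The skew Cauchy identity \cite[I.5, Example 26]{Mac} gives
$$\sum_\mu\chi_\mu(m)\,s_\mu(1^{k-1})z^{|\mu|}=(1-z)^{k-1}d_{k-1}(m)z^{\deg m}.$$
Put
$$\sigma_\varpi(z)=\sum_{v\geq0}d_{k-1}(\varpi^v)\,\omega(\varpi^v)\,|\varpi|^{-v}z^{v\deg\varpi}.$$
Since $d_k(\varpi^v)=\sum_{i\leq v}d_{k-1}(\varpi^i)$, the number $\sigma_\varpi(1)$ is the mean of $d_k$ on the $\varpi$-part of $F(f)$. It is finite, because $\omega(\varpi^v)$ is bounded in $v$. The description of $A(b,\mu)$ in Lemma \ref{stable} and the Chinese remainder theorem show that
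$$\mathcal A(z^c)=(1-z^c)^{k-1}\prod_{\varpi\mid\Delta}\sigma_\varpi(1)\prod_{\varpi\nmid\Delta}\sigma_\varpi(z)\qquad(|z|<1).$$
Using $1-z=\prod_\varpi(1-z^{\deg\varpi}/|\varpi|)$, we deduce that
$$\mathcal A(1)=c^{k-1}\lim_{z\to1^-}\prod_\varpi\Bigl(1-\frac{z^{\deg\varpi}}{|\varpi|}\Bigr)^{k-1}\sigma_\varpi(z).$$
For $\varpi\nmid\Delta$ we have $\omega(\varpi^v)=\omega(\varpi)\leq e$ for all $v\geq1$. So the logarithm of the factor at $\varpi$ is
$$(k-1)(\omega(\varpi)-1)\,z^{\deg\varpi}/|\varpi|+O(|\varpi|^{-2}),$$
uniformly for $0\leq z\leq1$. The prime number theorem for the curve $G=0$ over $\kappa$ gives
$$\sum_{\deg\varpi=i}\omega(\varpi)=c\,\mathbf 1_{c\mid i}\,q^i/i+O(q^{i/2}).$$
Hence $\sum(\omega(\varpi)-1)/|\varpi|$ converges when ordered by degree. The product $\mathfrak S_k(F)$ therefore converges to a positive number, and $\mathcal A(1)=c^{k-1}\mathfrak S_k(F)$ by Abel's theorem.
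\end{proof}

This completes the proof of Theorem \ref{divisor}.

\section{Generalization to smooth values}

We return to $F_1,\ldots,F_r$, and put $J=\lfloor u\rfloor+1$. Call a polynomial \emph{$y$-smooth} if all its prime factors have degree at most $y$. Let $\Phi_{n,y}$ be the part of degree $n$ of $\exp(\sum_{i\leq y}p_i/i)$.

The function attached to this exponential is multiplicative. Its generating series at a prime $\varpi$ is $\exp(\sum_{a\deg\varpi\leq y}X^a/a)$. Hence, for $\deg g=n$, we have $0\leq\Phi_{n,y}(g)\leq1$. Moreover, $\Phi_{n,y}(g)$ is the indicator that $g$ is $y$-smooth, unless $g$ is divisible by a power $\varpi^v$ of degree greater than $y$ with $v\geq2$. The next lemma disposes of this exception. Its proof is the square-free sieve argument of Ramsay \cite{Ra}.

\begin{lem}\label{powers}
Fix $0<\epsilon\leq1$. The proportion of $f\in\MM_N$ such that $\varpi^v\mid F(f)$ for some $\varpi\nmid\Delta$ and some $v\geq2$ with $v\deg\varpi>\epsilon N$ tends to $0$.
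\end{lem}

\begin{proof}
Suppose that $\deg\varpi=i\leq N/2$, and take the least allowed $v$. There are at most $e$ roots of $F$ modulo $\varpi^v$. So the primes of degree $i$ together account for a proportion at most $eq^{i-\min(N,vi)}\leq eq^{-\epsilon N/2}$.

For the primes of degree greater than $N/2$, divide $\MM_N$ into classes according to the derivative $f'$. Each class has the form $f_0+\{s^p:\deg s<N/p\}$. If $\varpi^2\mid F(f)$, then $\varpi$ divides the resultant in $x$ of $F$ and $F_t+f'F_x$. This resultant has degree $O(N)$. By separability, it vanishes identically for at most $e$ values of $f'$.

In any other class, only $O(1)$ primes of degree greater than $N/2$ can occur. Each of them divides $F(f)$ for at most $e$ members of the class, since $s^p$ modulo $\varpi$ determines $s$. The total proportion is thus $O(q^{-N/p}+q^{N/p-N})$.
\end{proof}

\begin{lem}\label{coefficients}
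Write $\Phi_{n,y}=\sum_\mu a_\mu(n,y)\,s_{(n-|\mu|,\mu)}$.
\begin{enumerate}
\item We have $|a_\mu(n,y)|\leq1$.
\item If $n/y\leq u$, then only $J$-admissible $\mu$ occur.
\item Fix $\mu$, and let $n\to\infty$ with $n/y\to u_0$. Then $a_\mu(n,y)$ tends to $\rho(u_0)$ if $\mu$ is empty, and to $0$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
The coefficient $a_\mu$ is the inner product of an irreducible character of $S_n$ with the indicator of the permutations whose cycles all have length at most $y$. The Cauchy-Schwarz inequality gives (1).

The function $\Phi_{n,y}$ is the part of degree $n$ of $(\sum_ih_i)\exp(-\sum_{i>y}p_i/i)$. It is therefore a combination of products of one $h_i$ with at most $\lfloor u\rfloor$ power sums. By the Murnaghan-Nakayama rule, every $\lambda$ that occurs is a union of at most $J$ border strips. Each strip meets the diagonal at most once, so $\lambda_{J+1}\leq J$. This proves (2).

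For (3), let $\beta(n,y)=\langle\Phi_{n,y},h_n\rangle$. This is the proportion of permutations with all cycles of length at most $y$, and it tends to $\rho(u_0)$ by Goncharov's theorem \cite{Go}. The exponential defining $\Phi_{n,y}$ is group-like for the coproduct, and $\Phi_{i,y}=h_i$ for $i\leq y$. So for $y\geq|\mu|$, formula (\ref{firstrow}) gives
$$a_\mu(n,y)=\sum_i(-1)^i\beta(n-|\mu|+i,y)\,\langle h_{|\mu|-i},s_{\mu/(1^i)}\rangle.$$
This tends to $\rho(u_0)\langle\sum_i(-1)^is_{(1^i)}h_{|\mu|-i},s_\mu\rangle$. The alternating sum is $1$ if $\mu$ is empty, and $0$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Put $y_j=\deg G_j(f)/u_j$. The primes dividing $\Delta$ have bounded degree. So for large $N$, the condition on $F_j(f)$ says that $g_j(f)$ is $y_j$-smooth. By Lemma \ref{powers} with $\epsilon=1/u$, the required proportion is, up to $o(1)$,
$$q^{-N}\sum_{f\in\MM_N}\prod_j\Phi_{\deg g_j(f),\,y_j}(g_j(f))=\sum_{\mathbf b,\mu}T_N(\mathbf b,\mu)\prod_ja_{\mu^j}(n_j,y_j).$$
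By Lemma \ref{coefficients}(1),(2) and Theorem \ref{mean}(3), the terms have a summable majorant independent of $N$. We may therefore pass to the limit term by term. Lemmas \ref{stable} and \ref{coefficients}(3) give the limit
$$\rho(u_1)\cdots\rho(u_r)\sum_{\mathbf b}A(\mathbf b,\emptyset).$$
Finally, $\sum_{\mathbf b}T_N(\mathbf b,\emptyset)=1$ for all large $N$, so $\sum_{\mathbf b}A(\mathbf b,\emptyset)=1$ by the same domination.
\end{proof}

\end{document}
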